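# Howe duality over every non-archimedean local field, with Jordan–Hölder multiplicity one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Howe duality for symplectic–orthogonal, unitary and quaternionic dual pairs over every non-archimedean local field, including those of characteristic 2. We also strengthen its conclusion. The small theta lift occurs exactly once among the composition factors of the big theta lift, and the matrix of multiplicities of small lifts in big lifts is unitriangular.

## 1. Results

### 1.1 Setting

Let $F$ be a non-archimedean local field of any characteristic, with a nontrivial additive character $\psi$. Let $(D,*)$ be $F$, a separable quadratic extension of $F$, or the quaternion division algebra over $F$, with its standard involution. For a sesquilinear form $c$ on a right $D$-space put $c^*(u,v)=c(v,u)^*$. Fix $\epsilon=\pm1$, and let $\Lambda$ denote the set of forms $c-\epsilon c^*$. A *type I pair* consists of two finite-dimensional spaces:

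- a space $U_b$ with a nondegenerate form $b\in\Lambda$;
- a space $U_f$ with a form $f$, taken modulo $\Lambda$, such that $f+\epsilon f^*$ is nondegenerate.

If $\operatorname{char}F\ne2$, these are the usual type I pairs. If $\operatorname{char}F=2$ and $D=F$, they consist of a symplectic space and an even-dimensional quadratic space. A subspace is *isotropic* if $b$, respectively $f$ modulo $\Lambda$, vanishes on it. Witt's theorem holds for both spaces.

Call the two spaces $W$ and $V$, **in either order**. Let $n,m$ be their dimensions and $G,H$ their isometry groups. If one space is odd orthogonal, replace the symplectic group by its metaplectic cover and consider only genuine representations. All representations are smooth and complex.

Let $\omega$ be a Weil representation of $G\times H$ (§3). For $\Pi\in\operatorname{Irr}H$ put
$$\Theta(\Pi)=(\omega\otimes\Pi^\vee)_H,$$
and let $\theta(\Pi)$ be its maximal semisimple quotient.

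### 1.2 Previous results

Howe duality says that $\theta(\Pi)$ is zero or irreducible, and determines $\Pi$ when it is nonzero. For $\operatorname{char}F\neq2$ it is known:

- Kudla [K1] proved that $\Theta(\Pi)$ has finite length and treated cuspidal $\Pi$.
- Waldspurger [Wa] treated odd residue characteristic.
- Gan–Takeda [GT] treated symplectic–orthogonal and unitary pairs, and Gan–Sun [GS] treated quaternionic pairs.
- Mínguez [M] treated pairs of general linear groups (type II).

Versions with modular coefficients appear in [T] and [L]. Dual pairs in characteristic 2 were studied by Blasco [Bl], but I know of no proof of type I Howe duality there.

The stronger assertion $[\Theta(\Pi):\theta(\Pi)]=1$ counts all composition factors, not only quotients. It was recently proved by Geng–Wu [GW] over archimedean fields and by Wu [Wu] for $p$-adic type II pairs. For $p$-adic type I pairs, $\Theta(\Pi)$ is known to be irreducible or zero under a genericity condition (Chen–Zou [CZ]). Its structure is also known for tempered representations of symplectic–even orthogonal pairs [Mu].

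### 1.3 New results

**Theorem A.** *For every $F$ and every type I pair, each $\Theta(\Pi)$ has finite length. Let $\mathcal R=\{\Pi\in\operatorname{Irr}H:\Theta(\Pi)\ne0\}$.*

1. *$\theta(\Pi)$ is irreducible for $\Pi\in\mathcal R$, and $\theta$ is injective on $\mathcal R$.*
2. *$[\Theta(\Pi):\theta(\Pi)]=1$ for every $\Pi\in\mathcal R$.*
3. *There is a partial order on $\mathcal R$ such that $[\Theta(\Pi):\theta(\Pi')]\neq0$ implies $\Pi'\le\Pi$. Hence the $\Theta(\Pi)$, $\Pi\in\mathcal R$, are linearly independent in the Grothendieck group. In particular, the semisimplification of $\Theta(\Pi)$ determines $\Pi$.*

To my knowledge, (1) is new in characteristic 2, while (2) and (3) are new even over $\mathbb Q_p$.

The main step needs some notation. Put
$$s=\tfrac12(m-n-\kappa),$$
where $\kappa=1,-1,0,\frac12,-\frac12$ according as $G$ is symplectic, orthogonal, unitary, quaternionic of type C, or quaternionic of type D. Exchanging $W$ and $V$ changes $s$ to $-s$.

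For an isotropic $X\subset W$ of dimension $k\ge1$, write $W=X\oplus W_k\oplus X^*$. The stabilizer $P(X)$ has Levi factor $GL_k\times G_k$, where $GL_k=GL_k(D)$. Let $r_k$ and $\operatorname{Ind}$ be the normalized Jacquet and induction functors, with $r_k=0$ if there is no such $X$. Define $V_k$ and $H_k$ likewise.

Let $\nu(g)$ be the factor by which $g\in GL_k$ scales Haar measure on $D^k$. The modulus characters of the parabolic subgroups of $G$ and $H$ above are $\nu^{n+\kappa-k}$ and $\nu^{m-\kappa-k}$. The *exponent* of $\rho\in\operatorname{Irr}GL_k$ is the real number $e(\rho)$ for which $\rho\nu^{-e(\rho)}$ has unitary central character. Put
$$\mathcal Y=\{-|s|-\tfrac12,\ -|s|-\tfrac32,\ \dots\}.$$
Call a finite-length representation $A$ of $G$ or $H$ *good* if no composition factor $\rho\otimes\sigma$ of $r_1A$ has $e(\rho)\in\mathcal Y$. Tempered representations are good, by Casselman's criterion. Finally, for a representation $A$ of $H$, put
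$$TA=(\omega\otimes A)_H,\qquad T_iA=\operatorname{Tor}_i^H(\omega,A).$$

**Theorem B.** *Suppose $s\le0$, and let $A$ be a good representation of $H$. Then $T_iA=0$ for $i>0$, so $T$ is exact on good representations. Moreover, every subrepresentation of $TA$ equals $TA'$ for some subrepresentation $A'\subset A$. In particular, if $A$ is irreducible, then $TA$ is zero or irreducible.*

### 1.4 Method

We first prove Theorem B for very large $W$ by showing that $T$ is fully faithful. We then descend the Witt tower with Jacquet functors. Theorem A follows by counting composition factors of Jacquet modules. We do not use any known case of Howe duality, degenerate principal series, the MVW involution or the conservation relation.

Several ingredients are borrowed. The filtration in §3 is Kudla's [K1]. The reduction by highest derivatives comes from [M] and [GT], and Wu [Wu] applies it to multiplicities in type II. The functor $\Phi$ in §4 is the standard stable-range device of Howe and Li [Li]. The dimension shift in Proposition 4.3 follows [CZ]. Descent along a Witt tower is used to compute small theta lifts in [AG] and [BH].

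## 2. Jacquet modules

Call a representation *cuspidal* if every $r_k$ kills it. Thus split $O(2)$ has no nonzero cuspidal representations. Let $r_k^cA$ be the direct summand of $r_kA$ on which $GL_k$ acts cuspidally, so $r_1^c=r_1$.

In the metaplectic case we identify genuine representations of Levi subgroups with representations of $GL_k\times G_k$, using the standard unitary genuine character of the cover of $GL_k$. That character is absorbed into the unitary twists below.

We use the following standard facts. See [BZ], [R] and [SS], and [MVW] and [HM] for orthogonal and metaplectic groups.

**(R1)** The functors $r_k$ and $\operatorname{Ind}$ are exact, preserve finite length, respect cuspidal supports and satisfy Frobenius reciprocity. Cuspidal representations of $G$ form a semisimple direct factor of the category of representations. That category has finite homological dimension.

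**(R2)** Let $w$ exchange $X$ and $X^*$ and fix $W_k$. Twisting by $w$ negates exponents. For $A$ of finite length, $r_k(A^\vee)\cong((r_kA)^w)^\vee$. Consequently, if $A$ is irreducible and $B\subset r_kA$ is irreducible, then $A$ is a quotient of $\operatorname{Ind}B^w$.

**(R3)** (Geometric lemma.) For a representation $B$ of $GL_1\times G_1$, the module $r_1\operatorname{Ind}B$ has a filtration with three pieces. They are the canonical quotient $B$, the twist $B^w$, and $\operatorname{Ind}^{G_1}(r_1B)$. In the last piece, the outer $GL_1$ is the one produced by applying $r_1$ to $B$.

**(R4)** If $\rho_1,\dots,\rho_a\in\operatorname{Irr}D^\times$ have the same exponent, the induced representation $\rho_1\times\dots\times\rho_a$ of $GL_a$ is irreducible ([BZ], [MS]).

**Lemma 2.1.** *Every representation $A$ embeds in $I(A)=A_{\rm cusp}\oplus\bigoplus_{k\ge1}\operatorname{Ind}r_k^cA$.*

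*Proof.* The kernel $K$ of the natural map has no cuspidal part. By adjunction and exactness, $r_k^cK=0$ for all $k$. If $k$ were minimal with $r_kK\ne0$, transitivity of Jacquet functors would give $r_kK=r_k^cK$. So $K$ is cuspidal, hence zero. ∎

Suppose a uniformizer $\varpi\in F^\times\subset GL_1$ acts locally finitely on $r_1A$, as it does when $A$ has finite length. For $y\in\mathbb R$, let $E_yA\subset r_1A$ be the sum of its generalized eigenspaces with eigenvalue of absolute value $\nu(\varpi)^y$. The functor $E_y$ is exact, and its iterate $E_y^aA$ is a representation of $GL_1^a\times G_a$.

For irreducible $\pi$, let $a_y(\pi)$ be the largest $a\geq 0$ with $E_y^a\pi\ne0$. By (R2), $a_y(\pi^\vee)=a_y(\pi)$, and contragredients of good representations are good.

**Lemma 2.2.** *Let $y\neq0$, let $\pi$ be irreducible, and put $a=a_y(\pi)$. Then $E_y^a\pi$ has length $a!$, and all its composition factors have the same $G_a$-component. We denote this component by $\partial_y\pi$.*

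*Proof.* Take an irreducible quotient $\rho_1\otimes\dots\otimes\rho_a\otimes\sigma$ of $E_y^a\pi$. Then $E_y\sigma=0$ by maximality, and $\pi$ embeds in $I=\operatorname{Ind}((\rho_1\times\dots\times\rho_a)\otimes\sigma)$. Since $y\ne-y$, (R3) gives, in the Grothendieck group,
$$E_yI=\sum_i\rho_i\otimes\operatorname{Ind}\Big(\big(\textstyle\prod_{j\ne i}\rho_j\big)\otimes\sigma\Big).$$
So $E_y^aI$ has $a!$ composition factors, each with $G_a$-component $\sigma$.

Conversely, by (R4), $r_a\pi$ surjects onto $(\rho_1\times\dots\times\rho_a)\otimes\sigma$. The Jacquet module of $\rho_1\times\dots\times\rho_a$ to $GL_1^a$ has length $a!$, with all exponents equal to $y$. Hence $E_y^a\pi=E_y^aI$. ∎

**Lemma 2.3.** *Let $y\ne0$, and let $M$ have finite length with $E_y^2M=0$. Every $GL_1\times G_1$-subrepresentation $L\subset E_yM$ equals $E_yM'$ for some $M'\subset M$.*

*Proof.* Put $Q=E_yM/L$. Then $E_yQ=0$, and $Q^w$ has exponent $-y$. By (R3), the canonical map $E_y\operatorname{Ind}Q\to Q$ is an isomorphism. So applying $E_y$ to the adjunction map $M\to\operatorname{Ind}Q$ gives the quotient map $E_yM\to Q$. Take $M'=\ker(M\to\operatorname{Ind}Q)$. ∎

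## 3. The Weil representation

This section is standard when $\operatorname{char}F\ne2$. We give arguments that include characteristic 2.

### 3.1 Construction

Let $\mathbb W=U_b\otimes U_f$, with the relation $u\lambda\otimes v=u\otimes v\lambda^*$ for $\lambda\in D$. We also write $\mathbb W=W\otimes V$. Let $\operatorname{tr}:D\to F$ be the identity, the trace or the reduced trace. Forms $p$ on $U_b$ and $c$ on $U_f$ give the $F$-bilinear form
$$(p\otimes c)(u\otimes v,u'\otimes v')=\operatorname{tr}\big(p(u,u')\,c(v,v')^*\big),$$
whose transpose is $p^*\otimes c^*$.

Put $\beta=b\otimes f$. Its antisymmetrization $b\otimes(f+\epsilon f^*)$ is nondegenerate. The Heisenberg group is $\mathcal H=\mathbb W\times F$, with
$$(x,t)(x',t')=(x+x',\,t+t'+\beta(x,x')).$$

The quadratic form $q_c(x)=(b\otimes c)(x,x)$ has polarization $b\otimes(c-\epsilon c^*)$. It depends only on $c-\epsilon c^*$. Indeed, if $c=\epsilon c^*$ and $b=b_0-\epsilon b_0^*$, then $b\otimes c=b_0\otimes c-b_0^*\otimes c^*$ is alternating.

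An isometry $g$ of $U_b$ acts on $\mathcal H$ by $(x,t)\mapsto(gx,t)$. An isometry $h$ of $U_f$, with $f(h\cdot,h\cdot)=f+c-\epsilon c^*$, acts by $(x,t)\mapsto(hx,t+q_c(x))$. These are commuting actions by automorphisms. Replacing $f$ by $f+c-\epsilon c^*$ gives an equivariantly isomorphic group, through $(x,t)\mapsto(x,t+q_c(x))$.

Whenever we decompose $U_f=X\oplus U_0\oplus X^*$, we choose $f$ *adapted*: its only nonzero blocks are $X\times X^*$ and $U_0\times U_0$. With this convention, for any decomposition $W=X\oplus W_k\oplus X^*$, the map $x\mapsto(x,0)$ embeds $X\otimes V$ and $X^*\otimes V$ as subgroups of $\mathcal H$. They are stable under $P(X)\times H$ and $P(X^*)\times H$ respectively, since $\beta$ and the relevant $q_c$ vanish on them.

A *Weil representation* is a smooth representation of $(G\times H)\ltimes\mathcal H$, with an invariant inner product, whose restriction to $\mathcal H$ is the irreducible representation with central character $\psi$. Any two differ by a unitary character of $G\times H$. Such a twist affects neither exponents nor our theorems.

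**Lemma 3.1.** *A Weil representation exists.*

*Proof.* For $\operatorname{char}F\ne2$ see [K2] and [MVW]. Suppose $\operatorname{char}F=2$. The unitary operators implementing the actions on $\mathcal H$ give topological central extensions of the two groups by the circle [We]. We show that these extensions split and commute.

If one space is hyperbolic with maximal isotropic subspace $X$, the Schrödinger model gives a unitary action of the product of $GL(X)$ and the other group. For $D=F$, this splits the extension of the orthogonal group.

Let $K$ be any of the remaining groups. Adding an orthogonal summand to its space changes neither its extension $\tilde K$ nor its commutators with the other group. So we may assume that its space is hyperbolic of Witt index at least 3.

Then $K$ is the group of $F$-points of a connected reductive group (for type D see [KMRT, §13]). Let $K^+$ be the group of $F$-points of the simply connected cover of its derived group. The kernel of that cover has no nontrivial $F$-points. So $K^+$ is a closed, normal, perfect subgroup of $K$, and $K=K^+GL(X)$.

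Since $\psi$ is real-valued, complex conjugation shows that the class of $\tilde K$ has order at most 2. For an absolutely almost simple, simply connected, isotropic group over $F$, the universal topological central extension has kernel the group of roots of unity of $F$ ([PR], [P]). Here that group has odd order. So $\tilde K$ splits over $K^+$, and the splitting is unique, hence has normal image.

The extension also splits over $GL(X)$. The two splittings agree on the perfect group $[GL(X),GL(X)]\subset K^+$. Therefore $\tilde K/K^+$ is abelian. Extending the identity character of the circle to this group splits $\tilde K$.

The commutator with a fixed element of the other group is a character of $K$. It is trivial on $K^+$ and on $GL(X)$, hence trivial. Finally, the action is smooth: on a small compact open subgroup, a continuous splitting differs from the lattice-model splitting by a character with open kernel. ∎

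### 3.2 Mixed models

Let $W=X\oplus W_k\oplus X^*$, and let $N$ be the unipotent radical of $P(X)$. The coinvariants $\omega_{X\otimes V}$ form the irreducible Heisenberg representation attached to $W_k\otimes V$.

The group $GL(X)N$ acts trivially on this smaller Heisenberg group, so it acts on the coinvariants by a character. This character is trivial on $N$, because $GL(X)$ contracts $N$. Write it as $\chi\nu^{m/2}$, and write $\omega_{W_k,V}$ for the resulting representation of $G_k\times H$.

Sending $\phi\in\omega$ to the function $x\mapsto[\omega(x,0)\phi]\in\omega_{X\otimes V}$ gives the mixed model
$$\omega=C_c^\infty(X^*\otimes V)\otimes\omega_{W_k,V}.$$
Here $GL(X)\times G_k\times H$ acts linearly on the argument and by $\chi\nu^{m/2}\otimes\omega_{W_k,V}$ on the values. The inner product is the $L^2$ product. So $\chi$ is unitary and $\omega_{W_k,V}$ is a Weil representation.

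An isotropic $Y\subset V$ of dimension $k$ similarly gives $\chi'$ and $\omega_{W,V_k}$. Performing both descents, in either order, gives the same $\chi$, $\chi'$ and $\omega_{W_k,V_k}$. Indeed, the two resulting models differ by the partial Fourier transform between the dual spaces $X^*\otimes Y$ and $X\otimes Y^*$. This transform intertwines the unitarily normalized linear actions.

Fix a basis $(e_i)$ of $X^*$, and write $x=\sum e_i\otimes v_i$. For $u\in N$, the element $u^{-1}\cdot(x,0)$ is a product of an element of $X\otimes V$, an element $\xi(u,x)$ of the smaller Heisenberg group, and $(x,0)$. Hence
$$(u\phi)(x)=\xi(u,x)\,\phi(x).$$
Let $Z\subset N$ be the subgroup acting trivially on $X^\perp$. We need two facts.

**(M1)** *$Z$ acts at $x$ by a character $\psi_x$. We have $\psi_x=\psi_{x'}$ if and only if $(v_i)$ and $(v_i')$ have the same Gram matrix, taken modulo $\Lambda$ when $V=U_f$.*

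To see this, use the perfect pairing $\langle B,C\rangle=\sum\operatorname{tr}(B_{ij}C_{ij}^*)$ on matrices, for which conjugate transposition is self-adjoint. Write $z\in Z$ as $1+\zeta$.

- If $W=U_b$, then $B=(b(\zeta e_i,e_j))$ runs over all matrices with $B=\epsilon B^*$. The group law gives $\psi_x(z)=\psi(\langle B,(f(v_i,v_j))\rangle)$. The annihilator of these $B$ is $\Lambda$.
- If $W=U_f$, then $(f(\zeta e_i,e_j))=C-\epsilon C^*$ with $C$ arbitrary. Here $\beta(\zeta x,x)=2q_C(x)$. So $\psi_x(z)=\psi(q_C(x))=\psi(\langle(b(v_i,v_j)),C\rangle)$.

**(M2)** *Let $Y_x$ be the span of the $v_i$. The elements $\xi(u,x)$, $u\in N$, project onto $W_k\otimes Y_x$. If $Y_x$ is isotropic, they form exactly the subgroup $W_k\otimes Y_x$.*

The first claim holds because $N$ surjects onto $\operatorname{Hom}_D(X^*,W_k)$. For the second, the whole computation takes place inside the $G$-stable subgroup $W\otimes Y_x$ of $\mathcal H$.

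### 3.3 Kudla's filtration

Superscripts on $T_i$ indicate the pair of spaces. For a representation $B$ of $GL_k\times H_k$, put
$$\mathcal T_iB=\chi\chi'\otimes T_i^{W_k,V_k}B,\qquad \mathcal T=\mathcal T_0.$$
This is a representation of $GL_k\times G_k$. Terms involving a nonexistent space are zero. The pair $(W_k,V_k)$ has the same $s$ as $(W,V)$.

**Lemma 3.2.** *Let $A$ be a representation of $H$, and let $B$ be a $GL_k$-cuspidal representation of $GL_k\times H_k$. There are natural long exact sequences*
$$\cdots\to\mathcal T_i(r_k^cA)\to r_k^cT_iA\to\chi\nu^{s+1/2}\otimes T_i^{W_1,V}A\to\cdots,\tag{1}$$
$$\cdots\to\operatorname{Ind}\mathcal T_iB\to T_i\operatorname{Ind}B\to\operatorname{Tor}_i^{GL_1\times H_1}\big(\chi'\nu^{-s+1/2}\otimes\omega_{W,V_1},\,B\big)\to\cdots,\tag{2}$$
*where the third terms are replaced by $0$ if $k>1$.*

*Proof.* The group $N$ acts pointwise in the mixed model, so its coinvariants are computed stalk by stalk. By (M1) and (M2), the stalk at $x$ is zero unless $Y_x$ is isotropic. In that case it is $(\omega_{W_k,V})_{W_k\otimes Y_x}$. By Witt's theorem, these $x$ form one $GL(X)\times H$-orbit for each possible value of $j=\dim Y_x$. The orbits give a filtration of $r_k\omega$.

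The closed orbit $j=0$ contributes $\chi\nu^{s+k/2}\otimes\omega_{W_k,V}$. This has a $GL_k$-cuspidal part only when $k=1$.

If $0<j<k$, view $x$ as a linear map $X\to V$. The stabilizer of its kernel is a proper parabolic subgroup of $GL(X)$. Its unipotent radical fixes $x$ and acts trivially on the stalk. So this piece is parabolically induced and has no cuspidal part.

On the open orbit $j=k$, the stabilizer of $x$ consists of pairs $(g,p)\in GL(X)\times P(Y_x)$ that agree through $x$. It acts on the stalk by $\chi\chi'\nu^{m/2+(n-2k)/2}\otimes\omega_{W_k,V_k}$. This power of $\nu$ is the product of the square roots of the two modulus characters. So the open orbit contributes the subrepresentation
$$\operatorname{Ind}^H\big(\chi\chi'\otimes C_c^\infty(GL_k)\otimes\omega_{W_k,V_k}\big)\subset r_k\omega.$$

Now use Frobenius reciprocity in the form
$$\operatorname{Tor}_i^H(\operatorname{Ind}C,A)\cong\operatorname{Tor}_i^{GL_k\times H_k}(C,r_kA).$$
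The module $C_c^\infty(GL_k)$ is projective for either translation action, and tensoring with it over $GL_k$ is the identity functor. This gives (1). The same computation with $W$ and $V$ exchanged gives (2). ∎

If $A$ has finite length, (1) shows that $\varpi$ acts locally finitely on $r_1T_iA$. For $y\ne s+\frac12$ it gives $E_yTA\cong\mathcal T(E_yA)$. Iterating, we obtain
$$E_y^aTA\cong T^{W_a,V_a}(E_y^aA)\qquad(y\ne s+\tfrac12),\tag{3}$$
up to a unitary character of $GL_1^a$.

If $B$ has finite length and does not have the exponent $s-\frac12$, then (2) gives
$$T_i\operatorname{Ind}B\cong\operatorname{Ind}\mathcal T_iB.\tag{4}$$
Indeed, on the third terms of (2), the diagonal action of $\varpi-1$ is both invertible and zero.

## 4. The stable range

Say that $(W,V)$ is *stable* if the Witt index of $W$ is at least $m$. If $m=0$, then $\omega$ is a character and the statements of this section are trivial.

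Suppose the pair is stable and $m>0$. Take $\dim X=m$, and choose $x_0=\sum e_i\otimes v_i$ with $(v_i)$ a basis of $V$. Let $\Phi$ be the exact functor of $(Z,\psi_{x_0})$-coinvariants. It takes representations of $G$ to representations of $H'N$, where $H'\subset GL(X)$ is the copy of the isometry group of $V$ defined by $x_0$.

By (M1), $\Phi\omega$ is the space of sections over the orbit $Hx_0$. The isometry group of $V$ acts simply transitively on this orbit. Therefore, naturally in $A$,
$$\Phi TA\cong\omega_{W_m,V}\otimes A.$$
By (M2), $N$ acts irreducibly on the first factor, and it acts trivially on the second. The group $H'$ acts diagonally, up to a fixed character. By Schur's lemma,
$$\Phi T\text{ is fully faithful and preserves irreducibility.}\tag{5}$$
In particular, $T$ is faithful.

**Lemma 4.1.** *Let $(W,V)$ be stable and let $\Sigma\in\operatorname{Irr}H$ be cuspidal. Then $T\Sigma$ is irreducible, and $\operatorname{Hom}(A,\Sigma)\to\operatorname{Hom}(TA,T\Sigma)$ is bijective for every $A$.*

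*Proof.* First let $W$ be arbitrary. By (1),
$$r_k^cT\Sigma=0\quad(k>1),\qquad r_1T\Sigma=\chi\nu^{s+1/2}\otimes T^{W_1,V}\Sigma.\tag{6}$$
Lemma 2.1 and induction on $\dim W$ show that $T\Sigma$ is a union of finite-length subrepresentations. Since $\Sigma$ is cuspidal, $\Sigma^\vee\otimes T\Sigma$ is a direct summand of $\omega$. So $T\Sigma$ embeds in $\omega$ and has an invariant inner product. Hence it is semisimple.

Now let the pair be stable. Every nonzero $G$-subrepresentation $\tau\subset\omega$ has $\Phi\tau\ne0$. Indeed, $GL(X)x_0$ is dense in $X^*\otimes V$, so some $\phi\in\tau$ has $\phi(x_0)\ne0$, and evaluation at $x_0$ factors through $\Phi$. Since $\Phi T\Sigma$ is irreducible, $T\Sigma$ has exactly one irreducible summand.

A nonzero map $TA\to T\Sigma$ is therefore surjective, and it remains nonzero after applying $\Phi$. The last assertion now follows from (5). ∎

**Corollary 4.2.** *For every pair, $T$ preserves finite length.*

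*Proof.* By right exactness we may assume that $A$ is irreducible. If $A$ is cuspidal, add hyperbolic planes to $W$ until the pair is stable, and then descend using (6). Otherwise, by (R2), $A$ is a quotient of $\operatorname{Ind}B$ with $B$ irreducible and $GL_k$-cuspidal. Apply (2) in degree zero and induct on $m$. ∎

Let $\mathcal C$ be the category of finite-length representations of $H$ such that every general linear factor $\rho$ in the cuspidal support of every constituent satisfies
$$|e(\rho)|<-s-\tfrac12.$$
This excludes both exponents $s\pm\frac12$. The category $\mathcal C$ is closed under subquotients and under $A\mapsto I(A)$.

**Proposition 4.3.** *Let $(W,V)$ be stable. On $\mathcal C$:*

*(a) $T_i=0$ for $i>0$;*

*(b) $T$ is fully faithful;*

*(c) $T$ preserves irreducibility;*

*(d) every subrepresentation of $TA$ is $TA'$ for some $A'\subset A$.*

*Proof.* We induct on $m$. The pairs $(W_k,V_k)$ are stable and have the same $s$.

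Consider finite-length, $GL_k$-cuspidal representations $B$ of $GL_k\times H_k$ that satisfy the same bound on exponents. Each is the union of its invariants $B^K$ under compact open subgroups $K\subset GL_k$. The induction hypothesis applies to each $B^K$ as a representation of $H_k$, and taking $K$-invariants commutes with $T_i^{W_k,V_k}$.

It follows that, on such $B$, the higher $\mathcal T_i$ vanish, and $\mathcal T$ is fully faithful and preserves irreducibility. For fullness, the maps obtained on $K$-invariants glue to a $GL_k$-equivariant map because they are unique.

(a) Cuspidal representations are projective. So (4) gives $T_iI(A)=0$ for $i>0$. Hence $T_iA\cong T_{i+1}(I(A)/A)$ for $i>0$, with $I(A)/A\in\mathcal C$. Iterating and using finite homological dimension proves (a). In particular, $T$ is exact on $\mathcal C$.

(b) The map $\operatorname{Hom}(A,A')\to\operatorname{Hom}(TA,TA')$ is injective by (5). It is bijective for cuspidal $A'$ by Lemma 4.1. For $A'=\operatorname{Ind}B$ with $B$ as above, (4), (1) and induction give
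$$\begin{aligned}\operatorname{Hom}(TA,T\operatorname{Ind}B)&\cong\operatorname{Hom}(r_k^cTA,\mathcal TB)\cong\operatorname{Hom}(\mathcal Tr_k^cA,\mathcal TB)\\&\cong\operatorname{Hom}(r_k^cA,B)\cong\operatorname{Hom}(A,\operatorname{Ind}B).\end{aligned}$$
The second step uses that $B$ does not have the exponent $s+\frac12$. These spaces are finite-dimensional, so the injection is bijective in this case too.

For general $A'$, a map $TA\to TA'\subset TI(A')$ is therefore $T\alpha$ for some $\alpha:A\to I(A')$. By faithfulness, the composite of $\alpha$ with $I(A')\to I(A')/A'$ is zero. So $\alpha$ maps into $A'$.

(c) By Lemma 4.1 we may assume that $A$ is irreducible and not cuspidal. Then $A\subset\operatorname{Ind}B$ for some $B$ as above. The representation $TA$ is nonzero and has finite length. Choose an irreducible
$$\tau\subset TA\subset\operatorname{Ind}\mathcal TB.$$

By Frobenius reciprocity, $r_k^c\tau$ has a nonzero summand with exponent different from $s+\frac12$. By (1), this summand embeds in $\mathcal T(r_k^cA)$. By induction, any irreducible subrepresentation of it is isomorphic to $\mathcal T(\rho\otimes A_0)$ for a composition factor $\rho\otimes A_0$ of $r_k^cA$.

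The $w$-twist of this subrepresentation is $\mathcal T(\rho'\otimes A_0)$, with $\rho'$ cuspidal and $e(\rho')=-e(\rho)$. By (R2) and (4), $\tau$ is a quotient of $TA''$, where $A''=\operatorname{Ind}(\rho'\otimes A_0)\in\mathcal C$.

By (b), the composite $TA''\to\tau\subset TA$ is $T\alpha$ for a nonzero $\alpha:A''\to A$. Since $A$ is irreducible, $\alpha$ is surjective, and so is $T\alpha$. Thus $\tau=TA$.

(d) Let $0\ne L\subset TA$, and choose an irreducible $\tau\subset L$. By (a) and (c), $\tau\cong TA_1$ for a composition factor $A_1$ of $A$. By (b), the inclusion $\tau\subset TA$ comes from an embedding $A_1\subset A$. Pass to $A/A_1$ and induct on the length. ∎

## 5. Proof of Theorem B

Let $W^{(j)}$ be $W$ plus $j$ hyperbolic planes. The pair $(W^{(j)},V)$ has parameter $s-j$. Choose $t$ so large that $(W^{(t)},V)$ is stable and $A$ lies in its category $\mathcal C$.

Choose a Weil representation for $(W^{(t)},V)$ and descend it to each $(W^{(j)},V)$. After a harmless unitary twist of the original data, we may assume that we obtain $\omega$ at $j=0$. Write $T_i^{(j)}$ for the corresponding functors.

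The conclusions of Theorem B hold for $T^{(t)}$ on all subquotients of $A$, by Proposition 4.3. Assume that they hold for $T^{(j)}$, where $j\ge1$. Put
$$y=s-j+\tfrac12.$$
Since $s\le0$, we have $y\in\mathcal Y$. So $y\ne0$ and $E_yA=0$. Taking the exponent-$y$ part of (1) for $(W^{(j)},V)$ gives
$$E_yT_i^{(j)}A\cong\chi\nu^y\otimes T_i^{(j-1)}A,\tag{7}$$
naturally in the good representation $A$. Hence $T_i^{(j-1)}$ vanishes on all subquotients of $A$ for $i>0$.

For $(W^{(j-1)},V)$, the exponent excluded in (3) is $y+1$. So (3) and $E_yA=0$ give $E_yT^{(j-1)}A=0$. By (7), $E_y^2T^{(j)}A=0$.

Let $L\subset T^{(j-1)}A$. By (7) and Lemma 2.3, $\chi\nu^y\otimes L=E_yM'$ for some $M'\subset T^{(j)}A$. By assumption, $M'=T^{(j)}A'$ for some $A'\subset A$. Naturality of (7) gives $L=T^{(j-1)}A'$.

The same argument applies to each subquotient of $A$. Descending to $j=0$ proves the theorem. ∎

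## 6. Proof of Theorem A

Now $s$ has either sign. Finite length is Corollary 4.2. Let $SC=(\omega\otimes C)_G$ be the functor $T$ for the reversed pair. For irreducible $A$ and $\tau$,
$$\operatorname{Hom}_G(TA,\tau)=\operatorname{Hom}_{G\times H}(\omega,\tau\otimes A^\vee)=\operatorname{Hom}_H(S\tau^\vee,A^\vee).\tag{8}$$
Say that $\tau$ *occurs* if $S\tau^\vee\ne0$. By (8) and finite length, this means that $\tau$ is a quotient of $TA$ for some irreducible $A$.

Every $y\in\mathcal Y$ differs from $0$ and from $\pm s+\frac12$. So Lemma 2.2 applies to $y$, and (3) applies to both $T$ and $S$.

**Lemma 6.1.** *Let $A$ be irreducible, let $\tau$ be an irreducible quotient of $TA$, and let $y\in\mathcal Y$. Then $a_y(\tau)=a_y(A)$. If $a$ is this common value, then $\partial_y\tau$ is a quotient of $T^{W_a,V_a}\partial_yA$.*

*Proof.* By (3), $a_y(\tau)\le a_y(A)$. By (8) and (3) for $S$, $a_y(A^\vee)\le a_y(\tau^\vee)$. So equality holds.

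By (3), $T^{W_a,V_a}(E_y^aA)$ has $\partial_y\tau$ as a $G_a$-quotient. Irreducible representations of $D^\times$ are finite-dimensional. So, as an $H_a$-module, $E_y^aA$ is a finite successive extension of copies of $\partial_yA$. Right exactness finishes the proof. ∎

Fix a sequence $\mathbf y=(y_1,y_2,\dots)$ in $\mathcal Y$ that contains each element infinitely often. For irreducible $\pi$, put $\pi_0=\pi$ and $\pi_i=\partial_{y_i}\pi_{i-1}$, and define
$$d(\pi)=\big(a_{y_1}(\pi_0),\,a_{y_2}(\pi_1),\,\dots\big).$$
Order these sequences lexicographically. By Lemma 6.1, every irreducible quotient $\tau$ of $TA$ has $d(\tau)=d(A)$.

Call $\tau\in\operatorname{Irr}G$ *relevant for $A$* if $\tau$ occurs and $d(\tau)\ge d(A)$.

**Proposition 6.2.** *If $A$ is irreducible, then $TA$ has at most one relevant composition factor, counted with multiplicity.*

*Proof.* We induct on $m$, for all sequences $\mathbf y$ at once.

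*Case 1: $A$ is good and $s\le0$.* By Theorem B, $TA$ has length at most one.

*Case 2: $A$ is good and $s>0$.* By (3), $TA$ is good, and hence so is $C=(TA)^\vee$. The reversed pair has parameter $-s<0$, so Theorem B applies to $S$ and $C$.

The canonical pairing $\omega\otimes A\otimes C\to\mathbb C$ gives a map $SC\to A^\vee$. By Theorem B, its kernel is $SC'$ for some $C'\subset C$. Then $C'$ annihilates the image of $\omega\otimes A$, which is all of $TA$. So $C'=0$, and $SC$ has length at most one.

Since $S$ is exact on good representations, at most one composition factor $\tau$ of $TA$, counted with multiplicity, has $S\tau^\vee\ne0$.

*Case 3: $A$ is not good.* If $E_yA=0$ for some $y\in\mathcal Y$, then $E_y$ kills every composition factor of $TA$, by (3). So we may discard initial terms of $\mathbf y$ and assume that $a=a_y(A)>0$ for $y=y_1$.

Let $\tau$ be a relevant composition factor of $TA$. Then $a_y(\tau)\le a$ by (3), and $d(\tau)\ge d(A)$ forces equality. Since $\tau$ occurs, Lemma 6.1 shows that $\partial_y\tau$ occurs for $(W_a,V_a)$. Thus $\partial_y\tau$ is relevant for $\partial_yA$ with respect to $(y_2,y_3,\dots)$.

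We count the composition factors of the $GL_1^a\times G_a$-module $E_y^aTA$ whose $G_a$-component is relevant for $\partial_yA$. By Lemma 2.2, each relevant composition factor of $TA$ contributes $a!$ of them.

On the other hand, by (3), Lemma 2.2 and right exactness, $E_y^aTA$ has a filtration with $a!$ steps. Each step is a quotient of $\rho\otimes T^{W_a,V_a}\partial_yA$ for some $\rho\in\operatorname{Irr}GL_1^a$. By induction, each step contributes at most one factor to the count. The total is at most $a!$, so $TA$ has at most one relevant composition factor. ∎

Now let $\Pi\in\mathcal R$ and $A=\Pi^\vee$. Every irreducible quotient of $\Theta(\Pi)=TA$ is relevant for $A$. By Proposition 6.2, $\theta(\Pi)$ is irreducible and $[\Theta(\Pi):\theta(\Pi)]=1$.

If $\theta(\Pi)\cong\theta(\Pi')\cong\tau$, then both $\Pi$ and $\Pi'$ are quotients of $S\tau^\vee$, by (8). The result just proved, applied to the reversed pair, gives $\Pi\cong\Pi'$. This proves parts (1) and (2).

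Declare $\Pi'<\Pi$ when $d(\theta(\Pi'))<d(\theta(\Pi))$. Suppose that $\Pi'\not\cong\Pi$ and that $\theta(\Pi')$ is a composition factor of $\Theta(\Pi)$. It occurs and differs from $\theta(\Pi)$, so it is not relevant for $A$. Hence $\Pi'<\Pi$.

Finally, given a nontrivial linear relation among the classes of the $\Theta(\Pi)$, choose $\Pi$ maximal among those with nonzero coefficient. Then $\theta(\Pi)$ appears in no other term, a contradiction. This proves part (3). ∎
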